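\documentclass{article}
\usepackage[margin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[subsection]
\theoremstyle{plain}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Perf}{Perf}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\sExt}{\mathcal{E}xt}
\newcommand{\C}{\mathbb C}
\newcommand{\DD}{\mathbb D}
\newcommand{\PP}{\mathbb P}
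\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\uH}{\underline H}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Dh}{\mathrm D^{\mathrm{Hilb}}}
\newcommand{\Db}{\mathrm D^{\mathrm b}_{\mathrm{coh}}}

\title{Hilbert Modules over the Dolbeault Algebra and\\
Orlov's Theorem for Compact Complex Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a compact complex manifold we study the part of the contraderived category of the Dolbeault algebra formed by flat superconnections on Hilbert bundles. We prove that two such categories are equivalent as $\C$-linear triangulated categories if and only if the manifolds are Fourier--Mukai partners, and that every dg-equivalence is the Fourier--Mukai transform of a unique coherent kernel. The functors are not assumed to be continuous, and the manifolds need not be algebraic or K\"ahler. For coherent derived categories the first statement is known to be false. We also show that the category has a classical generator, that it is smooth and proper over the tensor category of Hilbert spaces, and that its Hochschild cohomology over this base is the continuous Hochschild cohomology of the Dolbeault algebra.
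\end{abstract}

\tableofcontents

\section{Introduction}
A smooth projective variety $X$ can be treated as a non-commutative space because the category $\Db(X)$ needs no additional structure. It has a generator \cite{BV}, its dg-functors are integral transforms \cite{Toe}, and by Orlov's theorem every exact equivalence $\Db(X)\to\Db(Y)$ is a Fourier--Mukai transform \cite{Orl}. For general compact complex manifolds this picture breaks down in two ways.
\begin{enumerate}
\item The category forgets the analytic structure. Verbitsky \cite{Ver} proved that all K3 surfaces with trivial Picard group have equivalent categories of coherent sheaves. Hence Orlov's theorem fails for them \cite[Proposition 4.22]{MS}.
\item The category is too small. It is the category of perfect modules over a smooth and proper dg-algebra only when $X$ is algebraic \cite{TV}.
\end{enumerate}

One remedy is to add a topology. Antweiler \cite{Ant} regards the Dolbeault algebra $\cA(X)$ as a Fr\'echet algebra and constructs its contraderived category. He shows that its \emph{continuous} Hochschild complex is the deformation complex of $X$ as a generalized complex manifold, and identifies it with the Hochschild complex of a discrete category when $X$ is projective. He proposes the contraderived category as a candidate for analytic quasi-coherent sheaves, and lists the modules with separable Hilbert fibres among its natural subcategories. In the same spirit, Antweiler and Block \cite{AB} propose to take equivalence by a kernel as the definition of equivalence.

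This leaves open whether there is a bare category which plays, for every compact complex manifold, the part that $\Db(X)$ plays for a projective one. We show that the modules with Hilbert fibres form such a category. Let $\cC(X)$ be the dg-category of flat $\bar\partial$-superconnections on bounded graded Hilbert bundles over $X$, and let $\Dh(X)$ be its homotopy category. It contains $\Db(X)$ as a full subcategory. We put no topology on its morphism spaces.

\begin{maintheorem}
Let $X$ and $Y$ be compact connected complex manifolds and let $\Phi:\Dh(X)\to\Dh(Y)$ be a $\C$-linear exact equivalence.
\begin{enumerate}
\item There is an invertible kernel $K\in\Db(X\times Y)$, unique up to isomorphism, such that $\Phi$ and the Fourier--Mukai transform $\Phi_K$ have isomorphic restrictions to the category of coherent sheaves.
\item If $\Phi$ is induced by a quasi-functor $\cC(X)\to\cC(Y)$, then this quasi-functor is isomorphic to $\Phi_K$.
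\end{enumerate}
Conversely, every invertible kernel induces a quasi-equivalence $\cC(X)\simeq\cC(Y)$.
\end{maintheorem}

The idea is that holomorphic families become \emph{linear} once Hilbert fibres are allowed. Let $G$ be the object given by the Hardy space of a coordinate polydisc, with its shift operators $S_1,\dots,S_n$. The skyscraper sheaf at a point $w$ of the polydisc is the Koszul complex of $S_1-w_1,\dots,S_n-w_n$ on $G$. This description involves one object and finitely many morphisms, so a linear functor respects it. Therefore $\Phi(\cO_w)$ depends holomorphically on $w$.

\subsection{Outline and statement of the results}
Section 2 develops the calculus of Hilbert modules. Two facts about them are essential. The coherent objects are exactly those with a finite-dimensional graded endomorphism algebra (Proposition \ref{coherence}). Passing to germs along a compact subset of $X$ is a Verdier localization (Proposition \ref{localization}).

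In Section 3 we construct the kernel and prove the Main Theorem. The construction also applies to fully faithful functors (Theorem \ref{kernel}). In particular, the surfaces which coherent sheaves cannot tell apart are now distinguished.

\begin{corollary*}[\ref{K3}]
Let $X$ and $Y$ be K3 surfaces with $\operatorname{Pic}(X)=0$. Then $\Dh(X)\simeq\Dh(Y)$ if and only if $X\cong Y$.
\end{corollary*}

We then describe all functors which commute with tensoring by Hilbert spaces. The base $\cC(\pt)$ is the tensor category of bounded complexes of Hilbert spaces, again without any topology.

\begin{theorem*}[\ref{toen}]
There are equivalences
\[\cC(X)\otimes_{\cC(\pt)}\cC(Y)\simeq\cC(X\times Y)\simeq\Fun_{\cC(\pt)}(\cC(X),\cC(Y)).\]
The Hochschild cohomology of $\cC(X)$ over $\cC(\pt)$ is $\HH^*_{\mathrm{cont}}(\cA(X))$.
\end{theorem*}

\begin{corollary*}[\ref{generator}]
For every $X$ there is a discrete dg-algebra $\Lambda_X$ with $\cC(X)\simeq\Perf(\Lambda_X)$. Two manifolds are Fourier--Mukai partners if and only if these dg-algebras are derived equivalent over $\C$.
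\end{corollary*}

\subsection{Relations to other work}
The description of $\Db(X)$ by superconnections of finite rank is due to Block \cite{Blo}; see also \cite{BSW,BR}. Sheaves with local resolutions by Banach bundles were studied by Leiterer \cite{Lei} and by Lempert and Patyi \cite{LP}. The Koszul complex of a commuting tuple of operators, viewed as a complex of sheaves, is a standard object of spectral theory \cite{EP}. That an operator encodes a holomorphic family is the starting point of Cowen and Douglas \cite{CD}. Our Sobolev model for direct images and the parametrix argument for it are close to the proof of Grauert's theorem in \cite{AB}.

Orlov's proof uses an ample sequence, which does not exist here. From it we use only the uniqueness of convolutions. Olander \cite{Ola} extended the theorem to smooth proper varieties. As in his proof, we first match the functor with a kernel on points and then study functors which fix all points. Our last step is a sheaf version of Eidelheit's theorem that automorphisms of the algebra of bounded operators are inner \cite{Eid}. Proposition \ref{localization} is an analogue of the localization theorem of \cite{TT}.

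Theorem \ref{toen} is deduced from a K\"unneth formula and self-duality, following \cite{BFN}. The use of idempotent algebras for closed subsets comes from Clausen and Scholze \cite{CS}, and K\"unneth formulas are known in condensed and bornological geometry, see for example \cite{KM}. Those results concern functors that are linear over a category of topological or bornological vector spaces. The Main Theorem makes no such assumption.

\section{Hilbert modules over the Dolbeault algebra}
\subsection{Notations and conventions}
Hilbert spaces are separable, possibly of finite dimension, and $H=\ell^2$. Their tensor product is the Hilbert tensor product. We write $B(V,W)$ for the bounded operators. Smoothness of operator-valued functions, including transition functions of Hilbert bundles, refers to the operator norm. For a Banach space $V$, the sheaf of $V$-valued holomorphic functions is $\cO^V$.

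The letters $X,Y$ denote compact connected complex manifolds, with $n=\dim X$, and $U$ denotes any complex manifold. The sheaf of $(0,*)$-forms is $\cA$. All functors are $\C$-linear. We regard pretriangulated dg-categories as $\C$-linear stable $\infty$-categories, so that quasi-functors are the exact functors between them. The standard results we use are stated in the Appendix as (A1)--(A6).

\begin{definition}
A \emph{Hilbert module} $E$ on $U$ is the sheaf of $(0,*)$-forms with values in a bounded graded smooth Hilbert bundle $E^\bullet$, together with a differential which is locally of the form $\bar\partial+\alpha$. Here $\alpha$ is a smooth operator-valued $(0,*)$-form of total degree $1$.

We write $\sHom(E,F)$ for the complex of fine sheaves of smooth $(0,*)$-forms with values in $B(E^\bullet,F^\bullet)$. Its global sections are the morphism complexes of a pretriangulated dg-category $\cC(U)$. Their cohomology is denoted by $\Hom^*(E,F)$, and $\Dh(U)=H^0\cC(U)$.
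\end{definition}

We call $E$ \emph{free} if $E^\bullet$ is trivial, and \emph{cohesive} if $E^\bullet$ has finite rank. The free module with fibre $V$ in degree $0$ and differential $\bar\partial$ is $\underline V$. Pullbacks, duals and tensor products are dg-functors, and $\cC(U)$ is symmetric monoidal with unit $\cO=\underline\C$. Two Hilbert modules can be glued along an isomorphism, because a partition of unity splits the filtration by form degree.

The global sections of a Hilbert module on $X$ form a graded-projective Fr\'echet $\cA(X)$-module. By uniform boundedness, our morphisms are exactly the continuous $\cA(X)$-linear maps. So $\Dh(X)$ is a full subcategory of the contraderived category, by \cite[\S2.3]{Ant}. By \cite{Blo,BSW}, the cohesive modules on $X$ form a full subcategory equivalent to $\Db(X)$, compatibly with pullbacks and tensor products. Objects isomorphic to cohesive modules are called \emph{coherent}.

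\subsection{Local structure}
The component of $\alpha$ of form degree $0$ is a globally defined bundle map $v$ with $v^2=0$. The \emph{fibre} of $E$ at $x$ is the complex $E_x=(E^\bullet_x,v_x)$. Its cohomology is taken algebraically, without closing the images. The \emph{support} of $E$ is the set of points at which the fibre is not exact.

For a bounded graded Hilbert bundle $N$, let $C(N)=(\cA\otimes N)\oplus d(\cA\otimes N)$ be the dg-module freely generated by $N$. It is a contractible Hilbert module with underlying bundle $N\oplus N[-1]$. We use it in two ways.

\emph{Stabilization.} A partition of unity exhibits any Hilbert bundle as a summand of the trivial bundle $H$. By the Eilenberg swindle, its sum with $H$ is trivial. Adding a suitable $C(N)$ thus makes any Hilbert module free.

\emph{Cancellation.} Let $N\subset E^\bullet$ be a graded subbundle such that $(1,v):N\oplus N[-1]\to E^\bullet$ is fibrewise injective with closed range. The induced map $C(N)\to E$ is split injective modulo the nilpotent ideal $\cA^{>0}$, hence split injective on graded modules. So $E$ is homotopy equivalent to $E/C(N)$, whose underlying bundle is $E^\bullet/(N\oplus vN)$.

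\begin{lemma}\label{basic}
Let $E$ be a Hilbert module on $U$.
\begin{enumerate}
\item The support of $E$ is closed, and on its complement $E\cong C(N)$ for some $N$. In particular, a morphism in $\Dh(U)$ is invertible if it is a quasi-isomorphism on all fibres.
\item If $U$ is connected and all fibres have finite-dimensional cohomology, then $E$ is homotopy equivalent to a cohesive module over every relatively compact open subset.
\item If $E_x$ and its dual $E_x^*$ have cohomology only in degree $0$, then near $x$ the module $E$ is homotopy equivalent to one whose bundle is concentrated in degree $0$.
\item Let $U$ be open in $U'$ and let $\supp E$ be compact. Then $E$ extends, up to homotopy equivalence, to a Hilbert module $E'$ on $U'$ with the same support. For every $F\in\cC(U')$, restriction to $U$ is bijective on $\Hom^*(E',F)$ and on $\Hom^*(F,E')$.
\end{enumerate}
\end{lemma}
\begin{proof}
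(1) Choose a metric. The fibre is exact if and only if $\Box=vv^*+v^*v$ is invertible, which is an open condition. Where it holds, cancel the image $N$ of the smooth projection $v^*v\,\Box^{-1}$. For the last statement apply this to the cone.

(2) Let $b$ be the largest degree in which the rank is infinite. Then $v(E^{b-1}_x)$ has finite codimension in $E^b_x$. In particular $b$ is not the lowest degree of $E$. Stabilize in degrees $b-1$ and $b$ so that $E^b$ is trivial. Surjectivity is an open condition, so over a compact set there is a finite-dimensional subspace $L$ for which $E^{b-1}\to E^b/L$ is onto. Cancel the orthogonal complement of its kernel. The rank in degree $b$ is now finite, and we continue by descending induction.

(3) By the hypothesis and the closed range theorem, $v_x$ has closed range. Extend $(\ker v_x)^\perp$ to a constant subbundle in a trivialization, and cancel it near $x$.

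(4) On $U\setminus\supp E$ we have $E\cong C(N)$. Let $N'$ be trivial with fibre $H$ in all degrees of $E$. Then $E\oplus C(N')\cong C(N')$ on this set. Use this isomorphism to glue $E\oplus C(N')$ to the module $C(N')$ on $U'\setminus\supp E$. The last claim holds because $\sHom(E',F)$ and $\sHom(F,E')$ are acyclic outside $\supp E$.
\end{proof}

The next lemma is the Koszul--Malgrange theorem, proved for finite rank superconnections in \cite{Blo}.

\begin{lemma}\label{KM}
Every Hilbert module is locally isomorphic to a free module for which $\alpha=v$ is a holomorphic function.
\end{lemma}
\begin{proof}
Work in a trivialization with fibre $V$ and suppose that $\alpha$ involves only $d\bar z_1,\dots,d\bar z_k$. By flatness it is holomorphic in $z_{k+1},\dots,z_n$. Write $\alpha=\alpha'+d\bar z_k\,\gamma$, where $\alpha'$ and $\gamma$ take values in the Banach algebra $\Lambda[d\bar z_1,\dots,d\bar z_{k-1}]\otimes B(V)$. Let $T$ be the Cauchy transform in $z_k$ and let $\chi(z_k)$ be a cut-off function for a small disc. Then $T\chi\gamma$ has small norm on bounded continuous functions. So $g=(1+T\chi\gamma)^{-1}1$ is invertible, has total degree $0$, and solves $\partial g/\partial\bar z_k+\gamma g=0$ where $\chi=1$. It is smooth by elliptic regularity and holomorphic in $z_{k+1},\dots,z_n$. Conjugating by $g$ replaces $k$ by $k-1$.
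\end{proof}

Put $\cB=\cO^{B(H)}$ and $\sigma(E)=\sHom(\uH,E)$, a complex of right $\cB$-modules. The complex of sheaves $E$ itself is a direct summand of $\sigma(E)$.

\begin{corollary}\label{sigma}
The functor $\sigma$ from $\cC(U)$ to the derived $\infty$-category of $\cB$-modules is fully faithful. For $E\in\cC(X)$ and $x\in X$ we have
\begin{equation}\label{points}
\Hom^i(\cO_x,E)\cong H^{i-n}(E_x),\qquad \Hom^i(E,\cO_x)\cong H^i(E_x^*),
\end{equation}
where $\cO_x$ is the skyscraper sheaf with stalk $\C$.
\end{corollary}
\begin{proof}
By (A1) we have $\sigma(\uH)\simeq\cB$. So $\sHom(E,F)\to R\sHom_\cB(\sigma E,\sigma F)$ is a quasi-isomorphism for $E=\uH$. By Lemma \ref{KM}, every $E$ is locally a finite complex of summands of $\uH$. This proves the first claim. For the second, put $E$ in holomorphic form near $x$, represent $\cO_x$ by the Koszul complex of the coordinates, and apply (A1).
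\end{proof}

\subsection{Direct images and integral transforms}
Let $p:X\times U\to U$ be the projection and let $E$ be a free module on $X\times U$ with fibre $V$. For $s\in\mathbb Z$ consider the graded Hilbert space
\[W^s=\bigoplus_q L^2_{s-q}(X,\Lambda^{0,q})[-q]\otimes V,\]
where $L^2_k$ is the Sobolev space of order $k$. Then $\bar\partial_X+\alpha$ is a smooth form on $U$ with values in $B(W^s)$. It defines a Hilbert module $p^s_*E$ on $U$. We put $p_*=p^0_*$ and write $\Gamma$ for $p_*$ when $U$ is a point.

This is a dg-functor on free modules, hence a quasi-functor on all Hilbert modules. By construction it commutes with base change in $U$ and satisfies $p_*(E\otimes p^*F)=p_*E\otimes F$. Direct images along two different compact factors commute.

\begin{lemma}\label{direct}
The inclusion of the sheaf-theoretic direct image $p_*\sigma(E)$ into $\sigma(p_*E)$ is a quasi-isomorphism. In particular, the Hilbert module $p_*E$ represents $Rp_*E$.
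\end{lemma}
\begin{proof}
It suffices to compare sections over $U$. Let $M^s$ be the Fr\'echet complex of sections of $\sigma(p^s_*E)$. By the Sobolev embedding theorem, $M^\infty=\bigcap_sM^s$ is the complex of sections of $\sigma(E)$ on $X\times U$.

Hodge theory on $X$ gives a pseudodifferential operator $Q$ of order $-1$ and degree $-1$ such that $1-[\bar\partial_X,Q]$ is smoothing. The commutator of $Q$ with a function has order $-2$. Its commutator with a form of positive degree has order $-1$ and does not lower the form degree. In both cases the commutator maps $W^s$ to $W^{s+1}$. Expanding $\alpha$ in eigenforms of the Laplacian of $X$, we see that $1-[\bar\partial+\alpha,Q]$ maps $M^s$ to $M^{s+1}$. It is a homotopy inverse to the inclusion $M^{s+1}\to M^s$.

The spectral projections of the Laplacian converge in norm to the inclusion $W^{s+1}\to W^s$. So $M^{s+1}$ lies in the closure of $M^\infty$ in $M^s$, and the claim follows from (A2).
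\end{proof}

For $K\in\cC(X\times Y)$ define $\Phi_K(E)=p_{Y*}(K\otimes p_X^*E)$, and define the convolution $L\circ K$ of two kernels by the usual formula. The compatibilities above give $\Phi_L\Phi_K\cong\Phi_{L\circ K}$. By Lemmas \ref{direct} and \ref{basic}(2), these operations preserve coherent objects and agree on them with the classical ones. A coherent kernel is \emph{invertible} if it has a two-sided coherent inverse for convolution. If there is one on $X\times Y$, we call $X$ and $Y$ \emph{Fourier--Mukai partners}.

\begin{proposition}\label{diagonal}
The quasi-functor $\Phi_{\cO_\Delta}$ is isomorphic to the identity of $\cC(X)$. The same holds on $\cC(X\times Y)$, with $Y$ as a parameter. Hence invertible kernels induce quasi-equivalences.
\end{proposition}
\begin{proof}
Let $D$ be a free module representing $\cO_\Delta$, and represent the counit $L\Delta^*\cO_\Delta\to\cO$ by a closed morphism $\epsilon:\Delta^*D\to\cO$. Restriction to the diagonal followed by $\epsilon$ is a natural map
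\[\sigma(D\otimes p_1^*E)\longrightarrow\Delta_*\sigma(E).\]
It is a quasi-isomorphism. Indeed, locally we may take $E$ in holomorphic form and $D$ to be the Koszul complex of the differences of coordinates, and then (A1) applies. Both sides are bounded complexes of fine sheaves. We obtain natural quasi-isomorphisms of $\cB$-modules
\[\sigma(\Phi_DE)\longleftarrow p_{2*}\sigma(D\otimes p_1^*E)\longrightarrow\sigma(E),\]
and conclude by Corollary \ref{sigma}. A parameter does not affect the argument.
\end{proof}

\subsection{Recognizing coherent objects}
\begin{proposition}\label{coherence}
An object $E\in\Dh(X)$ is coherent if and only if $\Hom^*(E,E)$ is finite-dimensional.
\end{proposition}
\begin{proof}
One direction is the Cartan--Serre finiteness theorem. For the other, let $E$ be free with fibre $V$, and let $(C,d)$ be its Fr\'echet complex of endomorphisms. Since the cohomology is finite-dimensional, $d$ has closed range and is open onto it.

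By (A3) there are finite rank contractions $e_j$ of $V$, of degree $0$, which converge strongly to $1$ and satisfy $de_j=[\alpha,e_j]\to0$ in $C^1$. Choose $u_j\to0$ in $C^0$ with $du_j=de_j$. The cocycles $e_j-u_j$ form a bounded sequence. Using a finite-dimensional complement to the coboundaries and passing to a subsequence, we can write
\[e_j=u_j+\ell_j+db_j,\]
where $\ell_j$ converges to some $\ell$. Since $d$ is open onto its range, we may take the $b_j$ bounded in the supremum norm.

Suppose that some fibre $E_x$ has infinite-dimensional cohomology. Then $v_xv_x^*+v_x^*v_x$ is not Fredholm. So there are unit vectors $\xi_m$ tending weakly to $0$ with $v_x\xi_m\to0$ and $v_x^*\xi_m\to0$. Evaluate the equation above at $x$, in form degree $0$. With $\lambda_m=\langle\ell(x)\xi_m,\xi_m\rangle$ we find
\[|\langle e_j\xi_m,\xi_m\rangle-\lambda_m|\le\varepsilon_j+\delta_m\qquad\text{for all }j,m,\]
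where $\varepsilon_j\to0$ and $\delta_m\to0$. Letting $j\to\infty$ shows that $\lambda_m\to1$. Letting $m\to\infty$ instead, and using that $e_j$ has finite rank, gives $1\le\varepsilon_j$ for all $j$. This is a contradiction. So Lemma \ref{basic}(2) applies.
\end{proof}

\subsection{Hardy modules and localization}
Let $\DD\subset\C^n$ be the open unit polydisc and $\mathsf H^2=\ell^2(\mathbb N^n)$ its Hardy space, with the commuting shifts $S_1,\dots,S_n$. Let $\Lambda$ be the exterior algebra of $\C^n$, placed in degrees $-n,\dots,0$, with the contractions $\iota_1,\dots,\iota_n$.

\begin{definition}
The \emph{Hardy module} $G$ is the free module on $\C^n$ with fibre $\mathsf H^2\otimes\Lambda$ and differential $\bar\partial+\sum_i(S_i-z_i)\iota_i$. The $S_i$ are closed endomorphisms of $G$, and $1\in\mathsf H^2$ defines a closed morphism $u:\cO\to G$.
\end{definition}

\begin{lemma}\label{hardy}
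\begin{enumerate}
\item $G$ is supported in $\overline\DD$, and $u$ is invertible over $\DD$.
\item For $x\in\DD$, the space $\Hom^*(G,\cO_x)$ is $\C$ in degree $0$, and $S_i$ acts on it by $x_i$.
\item $\Hom^i(G,G)=0$ for $i<0$.
\item For $w\in\DD$, the object $\cO_w$ is a convolution of the Koszul complex of the endomorphisms $S_1-w_1,\dots,S_n-w_n$ of $G$.
\end{enumerate}
\end{lemma}
\begin{proof}
In one variable, $S-x$ is invertible for $|x|>1$. For $|x|<1$ it is injective, and its range is a closed complement to the constants. Taking tensor products gives (1). Statement (2) follows, because $S_i$ is homotopic to $z_i$.

(3) By (A1), $\Hom^*(\uH,G)$ is the cohomology of the Koszul complex of the $S_i-z_i$ on entire functions with values in $B(H,\mathsf H^2)$. The operator $\tau f=\sum_\nu S^\nu\partial^\nu f/\nu!$ is an automorphism of this space, and $\tau(S_i-z_i)=-z_i\tau$. So the cohomology is concentrated in degree $0$. The module $G$ is an iterated extension of modules $\uH[j]$ with $j\ge0$, and the claim follows.

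(4) The total object of this Koszul complex is the module defined by the $2n$ operators $S_i-z_i$ and $S_i-w_i$. A linear change of basis replaces them by $S_i-z_i$ and $z_i-w_i$. So it is isomorphic to $G\otimes\cO_w$, which is $\cO_w$ by (1).
\end{proof}

Given a chart of $X$ whose image contains $\overline\DD$, we regard $\DD$ as a subset of $X$. By Lemma \ref{basic}(4), restriction identifies the triangulated categories of modules supported in $\overline\DD$ on $X$, on the chart and on $\C^n$. So $G$, $S_i$ and $u$ make sense in $\Dh(X)$, and Lemma \ref{hardy} holds there.

For a closed subset $Z\subset X$, let $\cC(X)_Z$ be the Verdier quotient of $\cC(X)$ by the modules whose support does not meet $Z$.

\begin{proposition}\label{localization}
For every open $W\supset Z$ there is a morphism $u_W:\cO\to G_W$ which is invertible near $Z$ and whose target is supported in $W$. Restriction induces an equivalence
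\[\cC(X)_Z\simeq\varinjlim_{W\supset Z}\cC(W).\]
\end{proposition}
\begin{proof}
Cover $Z$ by finitely many coordinate polydiscs $\DD_a$ with closures in $W$. Let $u_a:\cO\to G_a$ be their Hardy modules and put $I_a=\Cone(u_a)[-1]$. The module $\bigotimes_aI_a$ vanishes on $\bigcup\DD_a$, and its map to $\cO$ is invertible outside $\bigcup\overline\DD_a$. Let $G_W$ be the cone of this map.

For a module $F$ on $W$, the module $F\otimes G_W$ has the same germ along $Z$ and extends to $X$ by Lemma \ref{basic}(4). So the functor is essentially surjective. Now let $E,F\in\cC(X)$. The morphism $1\otimes u_W:F\to F\otimes G_W$ is invertible in $\cC(X)_Z$. By Lemma \ref{basic}(4), morphisms $E\to F\otimes G_W$ on $W$ extend uniquely to $X$. Applied to $(1\otimes u_W)f$ for a morphism $f:E\to F$ on $W$, this shows that the functor is full. If $f$ is defined on $X$ and vanishes on $W$, it shows that $(1\otimes u_W)f=0$. So the functor is faithful.
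\end{proof}

\section{Representability theorems for compact complex manifolds}
In the first two subsections, $\Phi:\Dh(X)\to\Dh(Y)$ is exact and fully faithful. We put
\[P_x=\Phi(\cO_x),\qquad P=\Phi(\cO_X).\]
These objects are coherent by Proposition \ref{coherence}. For open $U\subset X$ we write $p$ and $q$ for the projections of $U\times Y$ to $U$ and $Y$.

\subsection{Automatic analyticity}
\begin{proposition}\label{local}
Every point of $X$ has a neighbourhood $U$ with a perfect complex $\cK$ on $U\times Y$ such that, for all $x\in U$,
\[\cK|_{\{x\}\times Y}\cong P_x\qquad\text{and}\qquad Rp_*R\sHom(\cK,q^*P_x)\cong\cO_x[-n].\]
\end{proposition}
\begin{proof}
Let $G$ be the Hardy module of a polydisc $\DD$ around the point. Represent $\Phi(G)$ by a free module $\widetilde G$, with endomorphism dg-algebra $R$, and represent $\Phi(S_i)$ by cocycles $s_i\in R^0$. By Lemma \ref{hardy}(3) we have $H^{<0}(R)=0$.

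We first construct a Maurer--Cartan element $\mu=\mu_1+\dots+\mu_n$ with
\[\mu_1=\sum_is_i\iota_i,\qquad\mu_k\in R^{1-k}\otimes\Lambda^k[\iota_1,\dots,\iota_n].\]
We have to solve $d\mu_k=-\sum_{0<a<k}\mu_a\mu_{k-a}$. By induction the right-hand side is a cocycle, with coefficients in $R^{2-k}$. For $k=2$ it is exact because the $\Phi(S_i)$ commute. For $k>2$ it is exact because $H^{2-k}(R)=0$.

The element $\sum_iw_i\iota_i$ is graded central, has square zero and is holomorphic in $w\in\C^n$. Therefore
\[\cK=\Big(q^*\widetilde G\otimes\Lambda,\ d+\mu-\sum_iw_i\iota_i\Big)\]
is a Hilbert module on $\DD\times Y$. Its restriction to $\{w\}\times Y$ is a convolution of the Koszul complex of the endomorphisms $\Phi(S_i)-w_i$ of $\widetilde G$. Since $\Phi$ is linear and exact, Lemma \ref{hardy}(4) shows that $P_w$ is a convolution of the same complex. By (A4) the two are isomorphic. In particular, all fibres of $\cK$ have finite-dimensional cohomology. By Lemmas \ref{basic}(2) and \ref{KM}, $\cK$ is a perfect complex over any smaller polydisc $U$.

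The complex $Rp_*R\sHom(\cK,q^*P_x)$ is represented by $p_*(\cK^\vee\otimes q^*P_x)$. This is a holomorphic complex on $U$ with fibre $M\otimes\Lambda^*$, where $M=\Gamma(\widetilde G^\vee\otimes P_x)$. As $P_x$ is coherent,
\[H^*(M)=\Hom^*(\widetilde G,P_x)=\Hom^*(G,\cO_x)=\C,\]
and $s_i$ acts by $x_i$. The Hilbert complex $M$ is therefore homotopy equivalent to $\C$. Filter the sheaf of holomorphic sections by exterior degree. The first page of the spectral sequence has a single row, the dual Koszul complex of the functions $x_i-w_i$ on $U$. Its cohomology is $\cO_x$ in degree $n$.
\end{proof}

\subsection{The kernel}
\begin{lemma}\label{glue}
There is $K\in\Db(X\times Y)$ such that, for all $x\in X$,
\[\Phi_K(\cO_x)\cong P_x\qquad\text{and}\qquad Rp_*R\sHom(K,q^*P_x)\cong\cO_x[-n].\]
\end{lemma}
\begin{proof}
Call a perfect complex $\cK$ on $U\times Y$ a \emph{family} if it restricts to $P_x$ over every $x\in U$. We use (A5) throughout. Since $\Hom^*(P,P_x)=\C$, the complex $\mathcal N(\cK)=Rp_*R\sHom(q^*P,\cK)$ is a line bundle. Twisting $\cK$ by its inverse, we can arrange $\mathcal N(\cK)\cong\cO_U$. We then say that $\cK$ is normalized.

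We claim that two normalized families $\cK,\cK'$ over the same open set are isomorphic. The perfect complex $\mathcal L=Rp_*R\sHom(\cK,\cK')$ has fibres with cohomology $\Hom^*(P_x,P_x)$. This vanishes in negative degrees and is $\C$ in degree $0$. So $\mathcal L$ is locally a complex of vector bundles $\mathcal L^0\to\mathcal L^1\to\cdots$ with $\mathcal L^0$ of rank one. Its first differential vanishes at every point, hence is zero. Thus $\mathcal H^0(\mathcal L)$ is a line bundle with fibres $\Hom(P_x,P_x)$, and its global sections are the morphisms $\cK\to\cK'$. The natural map
\[\mathcal H^0(\mathcal L)\to\sHom(\mathcal N(\cK),\mathcal N(\cK'))\cong\cO_U\]
is bijective on fibres. The section corresponding to $1$ is an isomorphism over every $x$, which proves the claim.

Two complexes on open sets which are isomorphic on the intersection can be glued, by taking the fibre of the Mayer--Vietoris map. By Proposition \ref{local}, $X$ has a finite cover by open sets carrying normalized families. We glue them one at a time, normalizing after each step. The result is a family $K$ over $X$ which is locally on $X$ isomorphic to the families of Proposition \ref{local}. This gives the second formula near $x$. Away from $x$ it holds because $\Hom^*(P_{x'},P_x)=0$ for $x'\ne x$.
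\end{proof}

\begin{lemma}\label{linebundle}
Let $T\in\Db(X\times X)$ satisfy $\Phi_T(\cO_x)\cong\cO_x$ for all $x$. Then $T\cong\Delta_*\mathcal M$ for a line bundle $\mathcal M$.
\end{lemma}
\begin{proof}
The complex $T$ is supported on the diagonal, and $\mathcal M=Rp_{1*}T$ has fibres $\C$. So $\mathcal M$ is a line bundle and $T$ is a sheaf. For a local holomorphic function $f$, the function $p_2^*f-p_1^*f$ acts on $\mathcal M$ by an endomorphism which vanishes on every fibre. Hence it acts by zero, and $T$ is a module over $\cO_\Delta$.
\end{proof}

\begin{theorem}\label{kernel}
Let $\Phi:\Dh(X)\to\Dh(Y)$ be exact and fully faithful. Then there is $K\in\Db(X\times Y)$ such that $\Phi_K(\cO_x)\cong\Phi(\cO_x)$ for all $x$ and $\Phi_K:\Db(X)\to\Db(Y)$ is fully faithful. If $\Phi$ is an equivalence, then $K$ is invertible and can be chosen with $\Phi_K(\cO_X)\cong\Phi(\cO_X)$.
\end{theorem}
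\begin{proof}
Take $K$ from Lemma \ref{glue}. By (A5), the functor $\Phi_K$ on $\Db(X)$ has a right adjoint $\Phi_{K'}$ with $K'=K^\vee\otimes p^*\omega_X[n]$. By Lemma \ref{glue} we have $\Phi_{K'}\Phi_K(\cO_x)\cong\cO_x$. So $K'\circ K\cong\Delta_*\mathcal M$, and $\Phi_{K'}\Phi_K$ is the equivalence $\mathcal M\otimes-$.

By the triangle identity, the unit $\eta:E\to\mathcal M\otimes E$ becomes a split monomorphism after applying this equivalence. So $\eta$ is itself a split monomorphism. The fibres of its source and target have cohomology of the same dimension, hence $\eta$ is invertible. Thus $\Phi_K$ is fully faithful and $K'\circ K\cong\cO_\Delta$.

Now let $\Phi$ be an equivalence. If $\Phi_{K'}(E)=0$, then
\[\Hom^*(\cO_x,\Phi^{-1}E)=\Hom^*(P_x,E)=0\qquad\text{for all }x,\]
so $E=0$ by \eqref{points} and Lemma \ref{basic}(1). Applied to the cone of the counit, this gives $\Phi_K\Phi_{K'}\cong\id$ on $\Db(Y)$. By Lemma \ref{linebundle}, $K\circ K'\cong\cO_\Delta$.

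Finally, $\mathcal L=\Phi_{K'}(P)$ satisfies $\Hom^*(\mathcal L,\cO_x)=\C$ for all $x$, so it is a line bundle. Replace $K$ by $K\otimes p^*\mathcal L$.
\end{proof}

\subsection{Autoequivalences which fix all points}
\begin{theorem}\label{rigid}
Let $\Psi$ be an exact autoequivalence of $\Dh(X)$ with $\Psi(\cO_X)\cong\cO_X$ and $\Psi(\cO_x)\cong\cO_x$ for all $x$. Then $\Psi$ is isomorphic to the identity on coherent sheaves. If $\Psi$ is induced by a quasi-functor, then this quasi-functor is isomorphic to the identity.
\end{theorem}
\begin{proof}
\emph{Step 1: $\Psi$ is local.} By \eqref{points}, $\Psi$ preserves supports. So it acts compatibly on the quotients $\cC(X)_{\overline U}$, at the level of homotopy categories, for all open $U\subset X$. By Proposition \ref{localization}, the presheaf
\[U\longmapsto\Hom^i_{\cC(X)_{\overline U}}(E,F)\]
has sheafification $\sExt^i(E,F):=\mathcal H^i\sHom(E,F)$. Therefore $\Psi$ induces isomorphisms of sheaves
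\[\psi:\sExt^i(E,F)\longrightarrow\sExt^i(\Psi E,\Psi F)\]
which respect composition and extend its action on global morphisms.

Fix an isomorphism $\Psi\cO\cong\cO$. For $E=F=\cO$ we get an automorphism of the sheaf of $\C$-algebras $\cO$. It preserves the maximal ideal of each stalk, hence the values of functions. So it is the identity. It follows that
\[\mathcal H^i(F)=\sExt^i(\cO,F)\longrightarrow\mathcal H^i(\Psi F)\]
is an $\cO$-linear isomorphism, natural in $F$. Since $\Psi$ preserves coherent objects, the first claim follows.

\emph{Step 2: $\Psi$ fixes $\uH$.} Put $E=\Psi\uH$. By \eqref{points}, the fibres of $E$ and their duals have cohomology only in degree $0$. By Lemmas \ref{basic}(3) and \ref{KM}, $E$ is locally isomorphic in $\Dh$ to a module $\underline V$. Locally, Step 1 then provides isomorphisms
\[\psi:\cO^H\to\cO^V,\qquad\psi':\cO^{H^*}\to\cO^{V^*},\qquad\langle\psi'\lambda,\psi f\rangle=\langle\lambda,f\rangle.\]
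If $f(x)=0$, then $(\psi f)(x)=0$, because $\psi'$ is onto. Hence $(\psi f)(x)=T(x)f(x)$ for linear maps $T(x):H\to V$. For $\lambda\in V^*$, the functional $\lambda\circ T(x)=(\psi'^{-1}\lambda)(x)$ is continuous. So $T(x)$ is bounded by the closed graph theorem. For each $h\in H$ the function $T(x)h=(\psi h)(x)$ is holomorphic, so $T$ is holomorphic by (A1). The same reasoning for $\psi^{-1}$ shows that $T$ is invertible.

Thus $\psi:\cO^H\to\sExt^0(\cO,E)$ is locally given by a unique invertible section of $\sExt^0(\uH,E)$. By uniqueness these sections glue. The sheaves $\sExt^i(\uH,E)$ vanish for $i\ne0$, so we obtain an isomorphism $\uH\cong\Psi\uH$ in $\Dh(X)$. Under this identification, $\psi$ is the identity of $\cO^H$. It is then also the identity of $\cB=\sExt^0(\uH,\uH)$, which acts faithfully on $\cO^H$.

\emph{Step 3.} Suppose that $\Psi$ is a quasi-functor. By the universal property of Verdier quotients, it extends to an autoequivalence of the presheaf of $\infty$-categories $U\mapsto\cC(X)_{\overline U}$. Restriction maps this presheaf to $U\mapsto\cC(U)$, and by Proposition \ref{localization} this map is an equivalence on stalks. Sheafify the morphism complexes and use the isomorphism of Step 2. We get an automorphism $\theta$ of the sheaf of dg-algebras $\sHom(\uH,\uH)\simeq\cB$, together with an equivalence of modules
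\[\sigma(F)\simeq\theta^*\sigma(\Psi F),\]
natural in $F\in\cC(X)$. As $\cB$ is concentrated in degree $0$, its space of automorphisms is discrete. So $\theta$ is the identity by Step 2. Hence $\sigma\simeq\sigma\Psi$, and Corollary \ref{sigma} gives $\Psi\simeq\id$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
The converse statement is Proposition \ref{diagonal}. Given $\Phi$, take the invertible kernel $K$ of Theorem \ref{kernel} and apply Theorem \ref{rigid} to $\Psi=\Phi_{K^{-1}}\Phi$. This proves (2) and the existence in (1). If $K_1$ is another kernel as in (1), then the transform of $K^{-1}\circ K_1$ fixes $\cO_X$ and all $\cO_x$. So $K_1\cong K$ by Lemma \ref{linebundle}.
\end{proof}

\begin{corollary}\label{K3}
Let $X$ and $Y$ be K3 surfaces with $\operatorname{Pic}(X)=0$. Then $\Dh(X)$ and $\Dh(Y)$ are equivalent as $\C$-linear triangulated categories if and only if $X\cong Y$.
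\end{corollary}
\begin{proof}
An equivalence yields an invertible kernel, and an invertible kernel induces a Hodge isometry of the Mukai lattices, also in the non-projective case \cite[\S4]{MS}. The integral $(1,1)$-classes of the Mukai lattice of $X$ form $H^0\oplus H^4$. By comparing ranks, the same holds for $Y$. The orthogonal complements $H^2(X,\mathbb Z)$ and $H^2(Y,\mathbb Z)$ are therefore Hodge isometric, and the global Torelli theorem gives $X\cong Y$.
\end{proof}

\subsection{Generators and Hochschild cohomology}
We first observe that $\cC(X)$ is idempotent complete. The functor $H\otimes-$ extends to the idempotent completion and satisfies $E\oplus(H\otimes E)\cong H\otimes E$. So the completion has trivial Grothendieck group, and (A6) applies. Tensor products below are taken among small idempotent complete stable $\infty$-categories.

\begin{theorem}\label{toen}
The exterior product and the assignment $K\mapsto\Phi_K$ are equivalences
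\[\cC(X)\otimes_{\cC(\pt)}\cC(Y)\xrightarrow{\ \kappa\ }\cC(X\times Y)\longrightarrow\Fun_{\cC(\pt)}(\cC(X),\cC(Y)).\]
The $\cC(\pt)$-module $\cC(X)$ is dualizable, that is, smooth and proper. As graded vector spaces,
\[\HH^*(\cC(X)/\cC(\pt))\cong\Ext^*_{X\times X}(\cO_\Delta,\cO_\Delta)\cong\HH^*_{\mathrm{cont}}(\cA(X)).\]
\end{theorem}
\begin{proof}
\emph{Step 1: $\kappa$ for $X=\PP^n$.} By Hodge theory, the Dolbeault complex of $\cO(a)$ is continuously homotopy equivalent to its cohomology. Hence for $E,F\in\cC(Y)$,
\[\Hom^*(\cO(a)\boxtimes E,\cO(b)\boxtimes F)=H^*(\PP^n,\cO(b-a))\otimes\Hom^*(E,F).\]
So $\Db(\PP^n)\otimes_\C\cC(Y)\to\cC(\PP^n\times Y)$ is fully faithful. Its image generates, by Beilinson's resolution of the diagonal, Proposition \ref{diagonal} and the projection formula. Thus it is an equivalence. Applying this to $Y$ and to a point shows that $\kappa$ is an equivalence.

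\emph{Step 2: $\kappa$ in general.} Write $\cD=\Ind\cC$. For closed $Z\subset X$, let $\mathbf 1_Z\in\cD(X)$ be the filtered colimit of the targets of all morphisms $\cO\to G'$ in $\cC(X)$ which are invertible near $Z$. For every $F$, the fibre of $F\to F\otimes\mathbf 1_Z$ is a colimit of modules supported away from $Z$. There are no non-zero morphisms from such a module to $F\otimes\mathbf 1_Z$, because each $G'$ maps to $G'\otimes G_W$ for arbitrarily small $W\supset Z$. Hence $\mathbf 1_Z$ is an idempotent algebra whose category of modules is $\Ind(\cC(X)_Z)$. Since $Y$ is compact, the same argument shows that the modules over its pullback to $X\times Y$ form $\Ind(\cC(X\times Y)_{Z\times Y})$.

The extension of $\kappa$ to ind-objects is $\cD(X)$-linear. By Proposition \ref{localization}, its base change to $\mathbf 1_Z$ depends only on $Y$ and on the germ of $X$ along $Z$. If $Z$ lies in a chart, this germ embeds in $\PP^n$, so the base change is an equivalence by Step 1.

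Cover $X$ by finitely many such sets $Z_a$. The tensor product of the fibres of the maps $\cO\to\mathbf 1_{Z_a}$ is a colimit of modules with empty support, so it vanishes. Consequently every $\cD(X)$-module category is the limit of its base changes to the algebras $\bigotimes_{a\in I}\mathbf 1_{Z_a}$, for non-empty $I$. So $\kappa$ is an equivalence.

\emph{Step 3: duality.} By the projection formula, $(E,E')\mapsto\Gamma(E\otimes E')$ is a $\cC(\pt)$-bilinear pairing on $\cC(X)$, and
\[\Phi_{E'\boxtimes F}(E)=\Gamma(E\otimes E')\otimes F.\]
So, through $\kappa$, the assignment $K\mapsto\Phi_K$ is the functor induced by this pairing. The object $\kappa^{-1}(\cO_\Delta)$ is a copairing. Both of its composites with the pairing are $\Phi_{\cO_\Delta}$, which is an equivalence by Proposition \ref{diagonal}. Hence the pairing is perfect, and $K\mapsto\Phi_K$ is an equivalence.

The Hochschild cohomology is the graded endomorphism space of the identity in the functor category. It is isomorphic to that of the invertible functor $\Phi_{\cO_\Delta}$, hence to $\Ext^*(\cO_\Delta,\cO_\Delta)$. By the Hochschild--Kostant--Rosenberg isomorphism this is $H^*(X,\Lambda^*T_X)$. The latter is $\HH^*_{\mathrm{cont}}(\cA(X))$ by \cite[\S3.2]{Ant}.
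\end{proof}

\begin{corollary}\label{generator}
The category $\Dh(X)$ has a classical generator. If $\Lambda_X$ is its endomorphism dg-algebra, then $\cC(X)\simeq\Perf(\Lambda_X)$. The manifolds $X$ and $Y$ are Fourier--Mukai partners if and only if $\Lambda_X$ and $\Lambda_Y$ are derived equivalent over $\C$.
\end{corollary}
\begin{proof}
By Theorem \ref{toen}, $\cO_\Delta$ lies in the thick subcategory generated by finitely many objects $E_a\boxtimes F_a$. So any $E\cong\Phi_{\cO_\Delta}(E)$ lies in the thick subcategory generated by the objects $\Gamma(E\otimes E_a)\otimes F_a$. Each of these is a finite complex of summands of $H\otimes F_a$. Thus $H\otimes\bigoplus_aF_a$ is a classical generator. The second claim follows from idempotent completeness, and the third from the Main Theorem.
\end{proof}

\subsection{Outlook}
Three questions remain open. For an exact equivalence without a dg-lift, we obtain the kernel and an isomorphism on coherent sheaves, but not an isomorphism of functors on all of $\Dh(X)$. Theorem \ref{toen} computes Hochschild cohomology over $\cC(\pt)$, and we make no claim about the Hochschild cohomology over $\C$. Finally, the proof of the Main Theorem uses the points and the structure sheaf of $X$. An extension to the curved and non-commutative Dolbeault algebras of \cite{AB} would need substitutes for them.

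\appendix
\section{Background from analysis and homological algebra}
We list the standard results used above.
\begin{itemize}
\item[(A1)] Let $V$ be a Banach space. The complex of $V$-valued $(0,*)$-forms resolves $\cO^V$, and $H^i(\C^n,\cO^V)=0$ for $i>0$. The Koszul complex of some of the coordinates, acting on germs of $\cO^V$ or on entire functions, resolves the corresponding functions on their common zero set. An operator-valued function which is holomorphic on each vector is holomorphic in norm. See \cite{EP}.

\item[(A2)] (Mittag-Leffler.) Let $M^0\leftarrow M^1\leftarrow\cdots$ be a system of Fr\'echet complexes with limit $M^\infty$. Suppose that the image of $M^{s+1}$ in $M^s$ lies in the closure of the image of $M^\infty$ for every $s$. Then $\varprojlim^1M^s=0$. In particular, if all transition maps are quasi-isomorphisms, so is $M^\infty\to M^0$.

\item[(A3)] (Quasicentral approximate units, \cite{Arv}.) Given a norm-separable set of operators on a separable Hilbert space, there are finite rank operators $0\le e_j\le1$ which converge strongly to $1$ and satisfy $\|[e_j,a]\|\to0$ for each $a$ in the set. The convergence is uniform on norm-compact subsets. On a bounded graded space one can take $e_j$ of degree $0$, by adding the degree projections to the set and compressing.

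\item[(A4)] (\cite[Lemma 1.5]{Orl}.) Let $A^\bullet$ be a bounded complex in a triangulated category with $\Hom^i(A^a,A^b)=0$ for $i<0$ and $a<b$. Then any two convolutions of $A^\bullet$, that is, total objects of Postnikov systems attached to it, are isomorphic.

\item[(A5)] Let $Y$ be a compact complex manifold of dimension $m$ and $p:U\times Y\to U$ the projection. By Grauert's theorem, $Rp_*$ preserves perfect complexes and commutes on them with derived restriction to points of $U$. On bounded complexes with coherent cohomology it has the right adjoint $p^*(-)\otimes\omega_Y[m]$ \cite{RRV}.

\item[(A6)] (\cite[Theorem 2.1]{Tho}.) The strictly full dense triangulated subcategories of an essentially small triangulated category correspond bijectively to the subgroups of its Grothendieck group.
\end{itemize}

\end{document}
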